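\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\o}{\omega}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\hF}{\widehat{F}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Uniform limits and the symplectic mapping class group]{Uniform limits and the
symplectic\\ mapping class group in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that on any closed symplectic four-manifold, an automorphism which is $C^0$-close
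to the identity is symplectically isotopic to it. This leads to a proof of the $C^0$ flux
conjecture in that dimension, and attaches a symplectic mapping class to every symplectic
homeomorphism.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M,\o)$ be a closed connected symplectic manifold, and $\Gamma = \pi_0(\Symp(M,\o))$
its symplectic mapping class group, formed with respect to the $C^\infty$-topology. When $M$
is a surface, $\Gamma$ is the usual topological mapping class group. For that reason the
Floer homology groups of Seidel \cite{seidel02}, with their quantum cap product, make sense
for orientation-preserving homeomorphisms and do not change under $C^0$-small perturbations.
In dimension four there is no such description of $\Gamma$: the quantum cap product detects
classes which are trivial even in the smooth mapping class group \cite{seidel08}. We will
show that the class of an automorphism is nevertheless determined by its approximate values.
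Fix a Riemannian metric, and write $d(\phi,\psi) = \max_x \mathrm{dist}(\phi(x),\psi(x))$.

\begin{theorem} \label{th:one}
Let $(M,\o)$ be a closed symplectic four-manifold. There is an $\epsilon>0$ such that every
$\phi \in \Symp(M,\o)$ with $d(\phi,\id) < \epsilon$ is symplectically isotopic to the
identity. The isotopy can be chosen so that its flux tends to zero with $d(\phi,\id)$.
\end{theorem}

Nothing is assumed about the topology of $M$ or the periods of $\o$. In particular, the
identity component $\Symp_0(M,\o)$ is $C^0$-closed in $\Symp(M,\o)$. The question whether
that is so goes back to Lalonde, McDuff and Polterovich \cite{lmp}. Apart from manifolds for
which $\Gamma$ acts faithfully on homology, the closed four-manifolds for which the answer
was known are the positive rational surfaces of type $\mathbb{D}$, treated by Atallah, Mak
and Wu \cite{amw}. Their proof relies on a computation of $\Gamma$. For Liouville domains,
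Jannaud \cite{jannaud1,jannaud2} used Floer homology to keep certain products of Dehn twists
out of the $C^0$-closure of the identity component. Our argument needs no information about
$\Gamma$, and no invariant which detects its elements.

\begin{theorem} \label{th:two}
For every closed symplectic four-manifold, $\Ham(M,\o)$ is $C^0$-closed in $\Symp(M,\o)$.
\end{theorem}

The $C^0$ flux conjecture is the weaker statement that $\Ham(M,\o)$ is closed in
$\Symp_0(M,\o)$. It has been proved under various topological assumptions
\cite{lmp,buhovsky}; see \cite{amw} for further discussion. Another consequence concerns the
group $\overline{\Symp}(M,\o)$ of symplectic homeomorphisms, which is the closure of
$\Symp(M,\o)$ in the homeomorphism group.

\begin{corollary} \label{th:homeo}
In dimension four, $\Symp(M,\o) \to \Gamma$ extends uniquely to a locally constant
homomorphism $\overline{\Symp}(M,\o) \to \Gamma$. This identifies $\Gamma$ with the group of
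connected components of $\overline{\Symp}(M,\o)$.
\end{corollary}

Hence any invariant of symplectic mapping classes, such as Floer homology with its module
structure on a simply connected monotone $M$, extends to symplectic homeomorphisms, just as
it does for surfaces.

For the proof we divide $M$ into a neighbourhood of a normal crossing divisor and a Weinstein
domain. The main step concerns the second piece. An embedding $\phi$ is called exact if
$\phi^*\lambda - \lambda$ is exact.

\begin{proposition} \label{th:weinstein}
Let $(W,\lambda)$ be a connected four-dimensional Liouville domain which is Liouville
homotopic to a Weinstein domain, and $V$ its completion. Any exact symplectic embedding
$W \to V$ which is sufficiently $C^0$-close to the inclusion is isotopic to it through exact
symplectic embeddings.
\end{proposition}

The difficulty is that $d(\phi,\id)$ gives no control over the almost complex structures
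between $J$ and $\phi_*J$, so their holomorphic curves cannot be confined to a coordinate
chart. We use the $C^0$ bound in a different way, namely to make $\phi$ periodic along
certain necks in the skeleton of $W$. A periodic embedding can be straightened by holomorphic
curves with no estimates at all. The error this causes is finite, and is absorbed by making
the neck very long, for which there is room in $V$. This cuts $\phi$ into pieces, each of
which can be handled separately. Afterwards, the Liouville flow brings the isotopy back into
$M$. We emphasize that the resulting isotopy need not be $C^0$-small, so that local
path-connectedness of $\Symp(M,\o)$ in the $C^0$-topology is not proved here.

{\em Acknowledgments.} Section \ref{sec:wrap} adapts Kirby's torus trick and Edwards'
wrapping construction \cite{edwards-kirby,siebenmann}. The combination of a stretched
foliation by spheres with inflation \cite{lalonde-mcduff} in section \ref{sec:products} is
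modelled on the work of Dimitroglou Rizell, Goodman and Ivrii \cite{dgi}. The idea of studying
$\Symp(M,\o)$ through its action on the skeleton of Biran's decomposition \cite{biran} is due
to Coffey \cite{coffey}. Weighted divisors for irrational classes, and their Liouville forms,
come from Opshtein \cite{opshtein}. Lemma \ref{th:divisor} is a weak version, for such
divisors, of a theorem of Giroux \cite{giroux}.

\section{Three analytic preliminaries\label{sec:prelim}}

We write $\Op(A)$ for an unspecified open neighbourhood of $A$. Isotopies are allowed to be
piecewise smooth in the time variable. The following facts about almost complex
four-manifolds \cite{gromov,ms} will be used freely. Distinct irreducible curves intersect
positively. A simple sphere with square zero and $c_1 = 2$ is embedded and regular, and its
deformations foliate a neighbourhood. If $\Sigma$ is a sphere and $G$ an open surface of
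finite type, both with area forms, then any compatible almost complex structure on
$\Sigma \times G$ which is a product outside a compact set determines a foliation by spheres
in the class $[\Sigma]$. This depends smoothly on the almost complex structure, and is
horizontal (its leaves are $\Sigma \times \{w\}$) outside a compact set.

\medskip
(a) Let $X$ be a symplectic four-manifold. Let $Y \subset X$ be an open subset, which is
symplectically identified with the complement of a divisor in a K\"ahler surface $\bar Y$,
not necessarily compact. Take an exhaustion of $Y$ by open sets $Y_n$, and embedded
symplectic spheres $A_n \subset X$ of bounded area such that $A_n \cap Y_n$ is a complex
curve. By Bishop's compactness theorem \cite{bishop}, a subsequence converges in $Y$ to a
complex curve with positive multiplicities, both as currents and locally in the Hausdorff
sense. The limit has finite area, so by Bishop's extension theorem its closure
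$A \subset \bar Y$ is analytic.

Let $U$ be a compact connected subsurface of the smooth part of $A \cap Y$. For large $n$,
the part of $A_n$ in a thin normal disc bundle over $U$ projects properly to $U$, with
positive degree. Some component has nonzero degree, and its fundamental group then has image
of finite index in $\pi_1(U)$. Since $A_n$ is simply connected, we get:

\begin{lemma} \label{th:bishop}
A subsequence of the $A_n$ converges in $Y$ to the restriction of a complex curve
$A \subset \bar Y$. Every loop in the smooth part of $A \cap Y$ has finite order in
$\pi_1(X)$. \qed
\end{lemma}

(b) Lemma \ref{th:bishop} will produce foliations whose leaves are nearly horizontal, with no
bound on derivatives across the leaves. To make them exactly horizontal we use the relation
between holomorphic motions and the Beltrami equation \cite{ahlfors-bers}. Let $P^\circ$ and
$F^\circ$ be closed connected Riemann surfaces with nonempty finite sets removed. Take
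$z_0 \in P^\circ$ and compact subsurfaces $P \Subset P' \subset P^\circ$,
$F \Subset F' \subset F^\circ$. Suppose that we have connected open sets $P_n$ exhausting
$P^\circ$, and smooth maps $u = u^n: P_n \times F' \to F^\circ$ with these properties:
$u(\cdot,w)$ is holomorphic; $u_z = u(z,\cdot)$ is an embedding; $u_{z_0}$ is the inclusion;
and $u^n(z,w) \to w$ uniformly on compact sets.

\begin{lemma} \label{th:motion}
For large $n$ there is a homotopy $(\tilde u_s)_{0 \leq s \leq 1}$ starting at $u$, and
constant outside a compact subset of the interior of $P' \times F'$, such that each
$\tilde u_s(z,\cdot)$ is an embedding and $\tilde u_1(z,w) = w$ near $P \times F$. Moreover,
the $z$-derivative of $\tilde u_s$ tends to zero as $n \to \infty$, uniformly on
$[0,1] \times P' \times F'$.
\end{lemma}

\proof The Beltrami coefficient $\mu_z(w) = \bar\partial u_z/\partial u_z$ is holomorphic in
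$z$, has norm less than one, and vanishes at $z_0$. Bounded holomorphic functions on
$P^\circ$ are constant. By Montel's theorem, $\mu$ and its $z$-derivative therefore tend to
zero uniformly on $P' \times F'$.

Choose $F \Subset F'' \Subset F'$. In $[0,1] \times P' \times F'$, let $Q_0$ be the set where
$s = 0$, $z \in \partial P'$ or $w \notin \mathrm{int}\,F''$, and let
$Q_1 = \{1\} \times P \times F$. Fix a cutoff function $\beta$ which equals $i$ near $Q_i$.
Fix two more, $\beta_0$ and $\beta_1$, such that $\beta_i = 1$ near $Q_i$ and $\beta_i$ is
supported in the interior of $\{\beta = i\}$. Set $\nu = (1-\beta)\mu$.

Take a holomorphic immersion $\zeta: F^\circ \to \C$ \cite{gunning-narasimhan}, and a bounded
right inverse $R: L^4 \to W^{1,4}$ of $\bar\partial$ on $F'$. For small $\nu$, the function
$\eta = R(1 - \nu\,\partial R)^{-1}(\nu\, d\zeta)$ solves
\[
\bar\partial(\zeta + \eta) = \nu\, \partial(\zeta + \eta).
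\]
It depends analytically on $\nu \in L^\infty$ as an element of $W^{1,4} \subset C^0$, so
$\eta$ and its $z$-derivative tend to zero uniformly. By elliptic regularity it is smooth in
$(s,z,w)$ away from $\partial F'$. Let $v = v_{s,z}: F' \to F^\circ$ be the map close to the
inclusion with $\zeta \circ v = \zeta + \eta$. It is holomorphic for the complex structure
defined by $\nu$, and has degree one over each point not too close to $\partial F'$. Hence it
is an embedding on a fixed neighbourhood of $F''$.

Near the support of $\beta_0$, the map $h_0 = u_z \circ v^{-1}$ is holomorphic in $w$. Near
the support of $\beta_1$ the same is true of $h_1 = v^{-1}$. By Cauchy's estimate, both
converge to the inclusion together with their $w$-derivatives. Differentiating
$u_z = h_0 \circ v$ and $\id = h_1 \circ v$ shows that their $z$-derivatives tend to zero.
Define $k = k_{s,z}$ by
\[
\zeta \circ k = \zeta + \beta_0\,(\zeta \circ h_0 - \zeta) + \beta_1\,(\zeta \circ h_1 - \zeta).
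\]
This converges to the inclusion in $C^1$, with respect to both $z$ and $w$. The composition
$\tilde u_s = k \circ v$ on $F''$ agrees with $u$ near $Q_0$ and with the inclusion near
$Q_1$. Extend it by $u$. \qed

\medskip
(c) Let $Z \subset X$ be a symplectic surface, with a tubular neighbourhood whose fibres are
symplectically orthogonal to it. Let $r: X \to X$ be given in the fibres by
$x \mapsto \chi(|x|)x$, where $\chi = 0$ near zero, $\chi(t) = 1$ for $t \geq \delta$, and
$0 \leq t\chi'(t) \leq \delta$. Suppose that a compact symplectic surface $A$ meets $Z$
transversally and positively. At an intersection point, its tangent plane is the graph of a
linear map $L$ from the normal plane to $TZ$, with $1 + \det L > 0$. For small $\delta$,
$r^{-1}(A)$ is a smooth surface. Where it differs from $A$, its tangent planes are
$O(\delta)$-close to graphs of $L \circ Dr$, the derivative being taken along the fibre.
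Since $0 \leq \det Dr \leq 1+\delta$, these planes are symplectic. If $A$ runs through the
fibres of a submersion $p$, the new surfaces are the fibres of the submersion $p \circ r$.
Thus:

\begin{lemma} \label{th:collapse}
Take a compact family of symplectic surfaces, or of foliations by such surfaces, positively
transverse to $Z$. For small $\delta$, replacing each surface $A$ by $r^{-1}(A)$ gives a
family of the same kind, whose members agree with normal fibres near $Z$. Nothing changes
where they agree with normal fibres on a fixed neighbourhood of $Z$. \qed
\end{lemma}

\section{Embeddings of products\label{sec:products}}

Let $G$ be a connected complete Liouville surface of finite type, and $F \subset G$ a
connected Liouville subdomain which is not a disc. No component of $G \setminus F$ is
relatively compact, so the boundary circles of $F$ have infinite order in $\pi_1(G)$. Let
$\Sigma$ be a sphere with an area form, $P \subset \Sigma$ a compact connected subsurface
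with nonempty boundary, and $X = \Sigma \times G$ with $\o = \o_\Sigma + \o_G$. We consider
symplectic embeddings $\phi: \Op(P \times F) \to X$ in two situations.
\begin{itemize}
\item[(A)] $Z$ is an interior point of $P$. The map $\phi$ is the identity near $Z \times F$,
and takes no other point of $P \times F$ to $Z \times G$. Moreover, $\pr_G \circ \phi$ is
homotopic to $\pr_G$.
\item[(B)] $P$ is an annulus with more than half the area of $\Sigma$, and $Z$ consists of
one point in each complementary disc. The map $\phi$ takes values in
$(\Sigma \setminus Z) \times G$, and is homotopic there to the inclusion.
\end{itemize}

\begin{lemma} \label{th:product}
In either situation, $\phi$ is isotopic to the inclusion through symplectic embeddings of
$\Op(P \times F)$ satisfying the same conditions.
\end{lemma}

\proof {\em Step 1: a foliation.} Choose slightly larger open subsurfaces $P^\circ \supset P$
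and $F^\circ \supset F$, near whose closures the assumptions still hold. Collapse their
boundary circles to get closed symplectic surfaces $\bar P$ and $\bar F$, and give these
complex structures. We are then in the setting of section \ref{sec:prelim}a, with
$Y = \phi(P^\circ \times F^\circ)$ and $\bar Y = \bar P \times \bar F$. Take compatible almost
complex structures $J_n$ on $X$ which agree with that of $\bar Y$ on an exhaustion $Y_n$,
agree with a product structure $J_0$ outside a compact set, and make $Z \times G$
holomorphic.

Let $A$ be a limit of $J_n$-spheres in the class $[\Sigma]$. A component of $A$ which is not
of the form $\bar P \times \{w\}$ surjects onto $\bar F$. It then contains a small loop in
$Y$ whose projection winds around a puncture of $F^\circ$. Such a loop has infinite order in
$\pi_1(X) = \pi_1(G)$, contradicting Lemma \ref{th:bishop}. So all components are horizontal.
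Their total multiplicity is at most one: in case (A) because the spheres meet $Z \times G$
only once, and in case (B) by comparing areas.

Fix $z_0 \in P$ and $F \Subset F' \Subset F^+ \subset F^\circ$, with $F^+$ compact. What we
have shown implies the following for every compact $P' \subset P^\circ$. If $n$ is large and
$w \in F'$, the $J_n$-sphere through $\phi(z_0,w)$ meets $\phi(P' \times F^+)$ precisely in
the graph of a holomorphic map $u^n(\cdot,w)$, and $u^n(z,w) \to w$ uniformly. Since the
spheres form a foliation, these maps satisfy the assumptions of Lemma \ref{th:motion}.
Replacing the graphs of $u^n$ by those of $\tilde u_s$ deforms the foliation, and for large
$n$ the leaves remain symplectic.

Fix such an $n$. Take the foliations for a path from $J_0$ to $J_n$ which keeps $Z \times G$
holomorphic, continue with the deformation just described, and apply Lemma \ref{th:collapse}
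along $Z \times G$. The outcome is a path $\mathcal F_t$ of foliations by symplectic spheres,
all horizontal near $Z \times G$ and outside a compact set. The foliation $\mathcal F_0$ is
horizontal everywhere, and $\phi$ maps the surfaces $\Op(P) \times \{w\}$, for
$w \in \Op(F)$, into distinct leaves of $\mathcal F_1$.

\smallskip
{\em Step 2: a smooth isotopy.} Choose a compactly supported isotopy $f_t$ of $X$ which takes
$\mathcal F_0$ to $\mathcal F_t$, preserves $Z \times G$, and in case (A) is the identity near
$Z \times G$. Then $f_1^{-1}\phi(z,w) = (a_w(z),h(w))$, where $a_w$ and $h$ are
orientation-preserving embeddings. We claim that by prolonging the isotopy, with the
foliation kept equal to $\mathcal F_1$, one can achieve $f_1 = \phi$ near $P \times F$.

In case (A), $h$ is the inclusion. By Smale's theorem \cite{smale}, the $a_w$ extend to a
family of diffeomorphisms of $\Sigma$ equal to the identity near $Z$, and the group of such
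diffeomorphisms is contractible. This proves the claim. In case (B), $h$ is homotopic to the
inclusion, hence is taken to it by a compactly supported isotopy of $G$. The $a_w$ extend to
diffeomorphisms of $\Sigma$ fixing both points of $Z$, and the group of these retracts to the
circle of rotations. The resulting obstruction in $H^1(F;\Z)$ vanishes, since
$f_1^{-1}\phi$ is homotopic to the inclusion in $(\Sigma \setminus Z) \times G$.

\smallskip
{\em Step 3: a symplectic isotopy.} If $v_t$ generates $f_t$, then $f_t^*\o = \o + d\xi_t$
with $\xi_t = \int_0^t f_\tau^*(i_{v_\tau}\o)\,d\tau$. The forms $f_t^*\o$ are positive on
horizontal spheres, and $d\xi_1 = 0$ near $P \times F$. Along $Z \times G$ the two factors
are orthogonal for $d\xi_t$, and $\xi_t$ vanishes on $T\Sigma$. In case (A), $\xi_t = 0$ near
$Z \times G$.

Let $\ell_c: X \to X$ be the identity on $\Sigma$ times the Liouville flow of $G$ at time
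$-\log(1+c)$, and consider
\[
\Omega(t,c,\theta) = \o + (1-\theta)\, d(\ell_c^*\xi_t)
= \ell_c^*\big((1-\theta) f_t^*\o + \theta\o + c\,\o_G\big).
\]
Because of positivity on horizontal spheres, this is symplectic if $\theta = 0$ and
$c \geq 0$, and also for all $\theta \in [0,1]$ if $c = c_0$ is large. Let $s \in [0,1]$
parametrize the path on which first $c$ goes from $0$ to $c_0$, and then $\theta$ from $0$ to
$1$. This gives forms $\Omega_{s,t}$ with $\Omega_{0,t} = f_t^*\o$ and
$\Omega_{s,0} = \Omega_{1,t} = \o$. Since $\ell_c(P \times F) \subset P \times F$, we also have
$\Omega_{s,1} = \o$ near $P \times F$.

Moser's argument in the $s$-direction, with the displayed primitives, yields compactly
supported diffeomorphisms $m_{s,t}$ such that $m_{s,t}^*\o = \Omega_{s,t}$, $m_{0,t} = f_t$
and $m_{s,0} = \id$. They preserve $Z \times G$, and in case (A) are the identity near it.
Follow $m_{s,1}$ from $s = 0$ to $1$, and then $m_{1,t}$ from $t = 1$ to $0$. The restriction
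of this path to $\Op(P \times F)$ is the desired isotopy. \qed

\section{Wrapping\label{sec:wrap}}

Let $F$ be a connected two-dimensional Liouville domain other than a disc, and $\hF$ its
completion. We use coordinates $(x,y,w)$ on $\R^2 \times \hF$, and the one-form
$\lambda = -y\,dx + \lambda_F$. It is preserved by the translations $T^\tau$ in
$x$-direction, and more generally by the lift $g_*(x,y,w) = (g(x),y/g'(x),w)$ of any
increasing diffeomorphism $g$ of $\R$. Call $L = [-3,3] \times \{0\} \times F$ the neck, and
$L_0 = \{(0,0)\} \times F$ its slice. Fix a neighbourhood $O$ of
$[-4,4] \times [-1,1] \times F$.

\begin{lemma} \label{th:neck}
Let $\phi: O \to \R^2 \times \hF$ be an exact symplectic embedding which is sufficiently
$C^0$-close to the inclusion. Then there is an isotopy of symplectic embeddings $\phi^t$ of
$\Op(L)$, with $\phi^0 = \phi$, such that:
\begin{itemize}
\item[(i)] $\phi^t = \phi$ where $|x| \geq 2$, and the remaining part is mapped into
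$\{|x| < 5/2\}$;
\item[(ii)] $\phi^1$ is the identity near $L_0$, and preserves the sign of $x$ on $L$;
\item[(iii)] for $p \in L_0$, the projection of $t \mapsto \phi^t(p)$ to $\hF$ is homotopic
to the short path between its endpoints.
\end{itemize}
\end{lemma}

\proof Let $\chi$ be a nondecreasing function with $\chi = 0$ on $(-\infty,-2/3]$ and
$\chi = 1$ on $[-1/3,\infty)$. For $0 \leq \tau \leq 1$ let $K_\tau$ be the lift of
$x \mapsto x - \tau + \tau\chi(x-\tau)$, and set
\begin{equation} \label{eq:wrap}
\phi_\tau = \phi \circ (K_\tau^{-1} \phi^{-1} K_\tau) \circ (T^\tau \phi\, T^{-\tau}).
\end{equation}
If $\phi$ is close enough to the inclusion, its image contains any prescribed compact subset
of $O$. Hence \eqref{eq:wrap} is defined, and uniformly close to the inclusion, on a fixed
neighbourhood of $[-2,2] \times [-\frac12,\frac12] \times F$. On the left, where
$K_\tau = T^{-\tau}$, the last two factors cancel. On the right, where $K_\tau = \id$, the
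first two do. Therefore
\[
\phi_\tau = \phi \quad \text{for } x \leq \tau - \tfrac34, \qquad
\phi_\tau = T^\tau \phi\, T^{-\tau} \quad \text{for } x \geq \tau - \tfrac14.
\]
We use these formulae to extend $\phi_\tau$ to $-3 \leq x \leq \tau+3$. Note that
$\phi_0 = \phi$.

The germs of $\phi_1$ at $x = 0$ and $x = 1$ are translates of each other. So the part in
between extends to an embedding $\phi_\infty$ which commutes with $T^1$. It descends to an
embedding
\[
\bar\phi: \Op(S^1 \times [-\tfrac12,\tfrac12] \times F) \longrightarrow S^1 \times \R \times \hF
\]
close to the inclusion. If $\phi^*\lambda - \lambda = dS$, the primitive for $\phi_1$ obtained
from the three factors of \eqref{eq:wrap} equals $S$ on the left and $S \circ T^{-1}$ on the
right. Hence $\bar\phi$ is exact.

We can now insert as many periods as we like. For $s = n+\tau$ with $n \geq 1$ an integer,
define
\[
\phi_s = \begin{cases}
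\phi_\tau & x \leq \tau, \\
T^\tau \phi_\infty T^{-\tau} & \tau \leq x \leq s, \\
T^s \phi\, T^{-s} & x \geq s.
\end{cases}
\]
The pieces agree near $x = \tau$ and $x = s$, and the two definitions for integer $s$
coincide. Each $\phi_s$ is close to the inclusion, uniformly in $s$, and is injective over
$x$-intervals of length $\frac14$. It is therefore an embedding.

Compactify $S^1 \times (-\frac34,\frac34)$ to a sphere by adding two points. Case (B) of
Lemma \ref{th:product} gives an isotopy from $\bar\phi$ to the inclusion inside
$S^1 \times \R \times \hF$. Every class in $H^1(S^1 \times F;\R)$ is dual to a complete
symplectic vector field on that manifold, and we can choose these to depend linearly on the
class. Composing with their time-one maps makes the isotopy exact, without changing its
endpoints. The track of a point, closed up by a short path, is central in
$\pi_1(S^1 \times \hF)$. The centre is generated by the rotations of $S^1$ and, if $F$ is an
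annulus, of $\hF$. After composing with such rotations, we may assume that the track is
contractible. Extend the isotopy to the flow of a compactly supported Hamiltonian $H_t$. Its
lift to $\R^2 \times \hF$ takes $\phi_\infty$ to the inclusion, and never changes $x$ by more
than some finite number $b$.

Take an integer $n$ much larger than $b$. Multiply the lift of $H_t$ by a function of $x$
which is supported in $(0,n)$ and equal to one on $[1,n-1]$, and let $\Psi_t$ be the
resulting flow. Then $\Psi_1\phi_n$ is the identity where $|x - n/2| \leq n/4$. Any point
which it maps to $\{x = n/2\}$ has $|x - n/2| \leq b+1$, and therefore lies in that
hypersurface itself. By connectedness, $\Psi_1\phi_n$ preserves the sign of $x - n/2$.

Finally, choose diffeomorphisms $c_s$ of $\R$ with $c_0 = \id$, $c_s(x) = x$ for
$x \leq -\frac32$, $c_s(x) = x-s$ for $x \geq s + \frac32$, and $c_n(n/2) = 0$. The required
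isotopy consists of $(c_s)_*\phi_s(c_s)_*^{-1}$ for $0 \leq s \leq n$, followed by
$(c_n)_*\Psi_t\phi_n(c_n)_*^{-1}$. \qed

\section{Weinstein domains\label{sec:weinstein}}

We now prove Proposition \ref{th:weinstein}. By \cite[Theorem 1.10]{giroux-pardon}, a
four-dimensional Weinstein domain is deformation equivalent to one obtained from
$D^2 \times F$ by attaching Weinstein handles along Legendrian lifts of exact simple closed
curves $\gamma_1,\dots,\gamma_k \subset F$, placed near distinct points of $\partial D^2$.
After a stabilization, $F$ is not a disc. Liouville homotopic domains have exact
symplectomorphic completions \cite[Proposition 11.8]{ce}. We may therefore use the following
model for $V$.

Divide $\C$ into $k$ open sectors. With its standard Liouville form, each of them is
isomorphic to the half-plane $H_j = \{x > 0\}$ with the form $\frac12(x\,dy - y\,dx)$. Choose
$f_j$, supported in the interior of $F$, such that $\lambda_F + df_j$ is the canonical form
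of $T^*\gamma_j$ near $\gamma_j$. The Liouville flow of that form extends this to an open
embedding $T^*\gamma_j \subset \hF$. Let $\Delta_j$ be the open disc obtained from
$(1,\infty) \times \gamma_j$ by adding a point at $x = \infty$, with radial coordinate
$x^{-2}$. Then
\[
V = (\C \times \hF) \cup T^*\Delta_1 \cup \dots \cup T^*\Delta_k,
\]
glued along $T^*((1,\infty) \times \gamma_j) = \{x > 1\} \times T^*\gamma_j \subset
H_j \times \hF$. Set
\[
\lambda_0 = \lambda_\C + \lambda_F + \textstyle\sum_j d(\chi_j f_j),
\]
where $\chi_j$ is a function of $x$ on $H_j$, zero for $x \leq \frac12$ and one for
$x \geq 1$. This extends over $T^*\Delta_j$, where its Liouville vector field is
$-q\,\partial_q + 2p\,\partial_p$, that of a Weinstein handle with core $\Delta_j$. Turning
off the terms $d(\chi_jf_j)$ linearly moves the attaching circles to the Legendrian lifts used
in \cite{giroux-pardon}. The skeleton of $\lambda_0$ is contained in
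$(P_0 \times F) \cup \bigcup_j \Delta_j$, where $P_0$ is a large disc from which the subsets
$\{x > 1\} \subset H_j$ have been removed. For $a > 1$, let $P_a$ be the union of $P_0$ with
the segments $[1,a] \times \{0\} \subset H_j$, and put
\[
K_a = (P_a \times F) \cup \Delta_1 \cup \dots \cup \Delta_k.
\]

If $\Lambda^s$ is the Liouville flow of $\lambda$, the maps $\Lambda^s\phi\Lambda^{-s}$,
$s \geq 0$, are exact symplectic embeddings of the growing domains $\Lambda^s(W)$. By applying
this for a fixed $s$, we may assume that $\phi$ is defined and $C^0$-close to the inclusion
on a large Liouville domain for $\lambda_0$, which contains $W$. The same construction for
$\lambda_0$, now with $s$ depending on $\phi$, turns an isotopy defined near the skeleton into
one defined on that whole domain. It is therefore enough to deform $\phi$ to the inclusion on
$\Op(K_5)$.

\smallskip
We first work on $\Op(K_8)$, and apply Lemma \ref{th:neck} twice in each $H_j$: to the neck
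centered at $x = 5$ with fibre $F$, and to the neck centered at $x = 15$ whose fibre is an
annulus around $\gamma_j$, with completion $T^*\gamma_j$. By (i), the parts which move stay
in disjoint slabs, and these slabs avoid the image of everything outside the respective
necks. So we obtain an isotopy of embeddings of $\Op(K_8)$. Denote its endpoint by $\phi$
again, and restrict it to $\Op(K_5)$.

By (ii), $\phi$ is now the identity near the slices. These cut $K_5$ into three kinds of
pieces. Apart from the slices, the pieces are mapped into the following disjoint open subsets
of $V$:
\begin{align*}
P_5 \times F & \longrightarrow \big(\C \setminus \textstyle\bigcup_j \{x \geq 5\}\big) \times \hF, \\
[5,15] \times \{0\} \times \gamma_j & \longrightarrow (5,15) \times \R \times \hF, \\
\Delta_j \cap \{x \geq 15\} & \longrightarrow T^*(\Delta_j \cap \{x > 15\}).
\end{align*}
We will deform $\phi$ to the inclusion on each piece, inside the corresponding open set and
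keeping it fixed near the slices.

On a piece of the first or second kind, (iii) and the asphericity of $\hF$ imply that the
$\hF$-component of $\phi$ is homotopic to the projection, relative to the slices. Since the
image is compact, we can replace the open subset of $\C$ by a bounded one, $B$, which is a
disc. Identify $B$ symplectically with the complement of a point $Z$ in a sphere $\Sigma$,
and extend $\phi$ by the identity over $\Op(Z)$. Let $P \subset \Sigma$ be a small regular
neighbourhood of the union of $Z$ and the base of our piece. Case (A) of Lemma
\ref{th:product}, with $G = \hF$, provides the isotopy. For the second kind, the role of $F$
in that lemma is played by a thin annulus around $\gamma_j$, which is a Liouville subdomain
for $\lambda_F + df_j$.

For a piece of the third kind the open set is $T^*\R^2$, and the image is a Lagrangian plane
which agrees with the zero section outside a compact set. By the theorem of Eliashberg and
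Polterovich \cite{ep}, any such plane is taken to the zero section by a compactly supported
Hamiltonian isotopy. After that, $\phi$ restricts to a compactly supported diffeomorphism of
$\R^2$, which can be removed by Smale's theorem and cotangent lifts. Once $\phi$ fixes the
zero section pointwise, conjugation with fibrewise dilations deforms its germ to the identity.

Together, these give an isotopy of symplectic embeddings of $\Op(K_5)$. It remains to check
exactness, for which one can test on the fibres $\{z\} \times F$, since any one of them
carries $H_1(K_5)$. The neck isotopies are stationary on $\{0\} \times F$, and the later ones
on the slices at $x = 5$. This completes the proof of Proposition \ref{th:weinstein}.

\section{Plumbings\label{sec:plumbing}}

Let $(M,\o)$ be a closed symplectic four-manifold. Let $D = \bigcup_i C_i$ be a union of
closed connected symplectic surfaces of positive genus, which meet transversally and
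positively in double points, called nodes. Suppose that
\begin{equation} \label{eq:weights}
[\o] = \textstyle\sum_i a_i\, \mathrm{PD}[C_i], \qquad a_i > 0.
\end{equation}
A {\em plumbing} of size $u$ is a neighbourhood $N = \bigcup_i N_i$ of $D$ of the following
form.
\begin{itemize}
\item $\pi_i: N_i \to C_i$ is the disc bundle $\{\rho_i < ua_i\}$ in a Hermitian line bundle,
where $\rho_i = \pi|\cdot|^2$. On it, $\o = \pi_i^*\o_i + d(\rho_i\alpha_i)$. Here $\alpha_i$
is a connection form with fibre integral one, and $d\alpha_i = -\pi_i^*\kappa_i$ with
$\kappa_i \geq 0$.
\item The $N_i$ overlap in disjoint bidiscs, one for each node. On such a bidisc $\pi_i,\pi_j$
are the two projections, $\alpha_i,\alpha_j$ are the angular forms, and
$\o = d\rho_i \wedge \alpha_i + d\rho_j \wedge \alpha_j$.
\item Each disc in which $C_i$ meets a bidisc lies in a larger closed disc, to which its
rotational symmetry extends, preserving $\o_i$ and $\kappa_i$. These {\em round discs} are
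disjoint, and $\kappa_i > 0$ outside their interiors.
\end{itemize}
For $v \leq u$ write $N(v) = \bigcup_i \{\rho_i < va_i\}$, and let $C_i(v)$ be the complement
in $C_i$ of the discs $\{\rho_j \leq va_j\}$ around the nodes.

\begin{proposition} \label{th:plumbing}
Any $\phi \in \Symp(M,\o)$ with compact support in a plumbing is Hamiltonian.
\end{proposition}

\proof Choose $v_1 < \dots < v_5 < u$ such that $\phi$ is supported in $N(v_1)$, and let
$S_i$ be the closure of $C_i(v_5)$.

\smallskip
{\em Step 1: spheres.} Let $X_i \to C_i(v_4)$ be the sphere bundle obtained from
$\{\rho_i \leq v_3a_i\}$ by collapsing the boundary circles, $Z_i \subset X_i$ the section
formed by the collapsed circles, and $E_i$ the class of a fibre. Set
$X = N(v_2) \cup \bigcup_i X_i$. This is an open symplectic manifold, and
$X \setminus \bigcup_i Z_i \subset N(v_3)$. The inclusion $N(v_2) \subset X$ is an isomorphism
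on $\pi_1$, and $N(v_2) \simeq D$ is aspherical. Hence every spherical class in $X$ is a
combination of the $E_j$. The coefficients are the intersection numbers with the $Z_j$.

Let $Y$ be the complement in $X$ of the closure of $N(v_1)$. The symplectic cut along
$\rho_i = v_1a_i$ adds a normal crossing divisor to $Y$. The resulting manifold $\bar Y$ is
again a union of disc bundles, completed to sphere bundles $\bar Y_i$ over $C_i(v_4)$. It has
a K\"ahler structure: take complex structures on the bases which are standard in the bidiscs,
the holomorphic structures defined by the $\alpha_i$, and a rotationally invariant complex
structure on the fibres which is standard for $\rho_i \leq v_2a_i$. The $Z_i$ and the
projections $\bar Y_i \to C_i(v_4)$ are then holomorphic. An irreducible compact curve in
$\bar Y$ cannot lie in a bidisc, so it meets some $\bar Y_i$. By properness, it is either a
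fibre or contains a finite branched cover of $C_i(v_4)$. In the second case it contains loops
of infinite order in $\pi_1(X)$.

Take compatible almost complex structures $J_0^n$ on $X$ which agree with that of $\bar Y$
outside the $1/n$-neighbourhood of $N(v_1)$, and which make the fibres of the $X_i$
holomorphic. Join $J_0^n$ to $J_1^n = \phi_*J_0^n$ by a path $J_t^n$, constant outside
$N(v_1)$. Let $X^c \subset X$ be a compact set whose interior contains the closure of
$N(v_1)$ and the fibres over all the $S_i$. Consider $J_t^n$-spheres in the class $E_i$ which
lie in $X^c$ and meet $Z_i$ over $S_i$. We claim that for large $n$, none of them touches
$\partial X^c$. Otherwise, Lemma \ref{th:bishop} gives a compact limit curve which touches
$\partial X^c$, and which by the preceding paragraph is a sum of fibres. Its intersections
with the $Z_j$ show that it is a single fibre over $S_i$, a contradiction.

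Fix such an $n$. By positivity of intersections with the $Z_j$, there is no bubbling in the
class $E_i$. So the space of pairs consisting of $t$ and a sphere as above is compact. Its
evaluation map to $[0,1] \times S_i$ is injective, and by the claim it is a local
diffeomorphism. It is therefore a diffeomorphism. The spheres are fibres for $t = 0$, and
images of fibres under $\phi$ for $t = 1$. For fixed $t$ and different $i$ they are disjoint.

Apply Lemma \ref{th:collapse} along the $Z_i$, parametrize the spheres, and use Smale's
theorem to adjust the parametrization at $t = 1$. By isotopy extension we get
$f_t \in \Diff(M)$, supported in $N(v_3)$ and with $f_0 = \id$, such that $f_t^*\o$ is
positive on the fibres of $N(v_3)$ over $S_i$, and $f_1 = \phi$ on those fibres. Write
$f_t^*\o = \o + d\xi_t$, with $\xi_t$ supported in $N(v_3)$ and $\xi_0 = 0$.

\smallskip
{\em Step 2: inflation.} Let $\beta$ be a nonincreasing function, equal to one on $[0,v_5]$
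and to zero near $u$. The form
\[
\Theta = -\textstyle\sum_i a_i\, d\big(\beta(\rho_i/a_i)\,\alpha_i\big)
\]
extends smoothly over $D$ and represents $[\o]$, by \eqref{eq:weights}. The formulae for $\o$
show that $\o^b = (1+b)^{-1}(\o + b\Theta)$ is symplectic for all $b \geq 0$. On $N(v_3)$,
$\Theta$ is the sum of pullbacks of nonnegative two-forms supported in the $S_i$, which are
positive wherever $\kappa_i$ is. Choose functions on the $C_i$ which are supported in
$\{\kappa_i > 0\}$ and equal to one near the closure of the complement of the round discs. Let
$\chi$ be their pullback to $N(v_3)$. The cohomologous forms
\[
\Omega(t,b,\theta) = (1+b)^{-1}\big(\o + d\xi_t - \theta\, d(\chi\xi_t) + b\Theta\big)
\]
are positive on the fibres over $S_i$. As in section \ref{sec:products}, they are symplectic
if $\theta = 0$, and for all $\theta \in [0,1]$ if $b = b_0$ is large.

Let $s$ parametrize the path on which first $b$ goes from $0$ to $b_0$, and then $\theta$ from
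$0$ to $1$. Moser's argument gives diffeomorphisms $m_{s,t}$ with
$m_{s,t}^*\o = \Omega_{s,t}$ and $m_{0,t} = f_t$. Going around the other three sides of the
square, we obtain a path $m_\sigma$ from $\id$ to $f_1$, and a function $b(\sigma)$ which
vanishes at both ends. For each node $e$, let $U_e \subset N(v_3)$ be the union of the fibres
over the interiors of the two round discs at $e$. Along our path,
$m_\sigma^*\o - \o^{b(\sigma)}$ has compact support in $U = \bigsqcup_e U_e$.

\smallskip
{\em Step 3: the nodes.} For each $b$, the manifold $(U_e,\o^b)$ is toric. Its moment image is
the union of two trapezoids in the positive quadrant, each with a corner at the origin. So it
is a star-shaped open subset of $\C^2$. We use two theorems of Gromov and McDuff about such
sets \cite[Sections 9.4 and 9.5]{ms}: a symplectic form which is standard outside a compact
subset is made standard by a compactly supported diffeomorphism; and the group of compactly
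supported symplectic automorphisms is connected.

By the first theorem, for each $\sigma$ there is a $g_\sigma \in \Diff_c(U)$ with
$g_\sigma^*m_\sigma^*\o = \o^{b(\sigma)}$. By Moser's argument it extends to nearby $\sigma$.
By the second theorem these local choices can be joined, if we let the path pause finitely
many times. The identity and $f_1^{-1}\phi$ are possible choices at the two ends, so we can
arrange that $g_\sigma$ runs from the former to the latter. Let $n_b$ be a Moser isotopy with
$n_b^*\o = \o^b$. Then
\[
\sigma \longmapsto m_\sigma\, g_\sigma\, n_{b(\sigma)}^{-1}
\]
is a path in $\Symp(M,\o)$ from $\id$ to $\phi$. In $\Diff(M)$ it is homotopic, rel
endpoints, to a path supported in $N(v_3)$. Every loop in $M$ can be moved out of $N(v_3)$, so
the flux is zero. \qed

\section{Donaldson divisors\label{sec:divisors}}

It remains to decompose an arbitrary closed symplectic four-manifold into the two kinds of
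pieces considered above.

\begin{lemma} \label{th:divisor}
After rescaling $\o$, there is a divisor $D$ as in section \ref{sec:plumbing} which admits a
plumbing, a primitive $\lambda$ of $\o$ on $M \setminus D$, and an exhausting function $\psi$
on $M \setminus D$, with the following properties. The integrals of $\lambda$ over small
meridians of $C_i$ tend to $-a_i$. For some $R$, the function $\psi$ has positive derivative
along the Liouville vector field on $\{\psi \geq R\}$. The Liouville domain $\{\psi \leq R\}$
is Liouville homotopic to a Weinstein domain.
\end{lemma}

\proof Fix a compatible $J$, with metric $g$. For large $k$, write $k[\o] = \sum_i a_ie_i$,
where the $e_i$ are integral classes at bounded distance from $k[\o]$, $\sum_i a_i = 1$, and
the $a_i$ are bounded below by a positive constant. To do that, translate a fixed large
lattice simplex so that $k[\o]$ lies near its centre. Take Hermitian line bundles $L_i$ with
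curvature $-2\pi\sqrt{-1}(k\o + \eta_i)$, where $\eta_i$ is the harmonic form in the class
$e_i - k[\o]$. The $\eta_i$ are bounded, and $\sum_i a_i\eta_i = 0$.

From now on norms refer to the metric $kg$, and constants are independent of $k$. We use
Donaldson's theorem \cite{donaldson} in the form given by Auroux \cite[Theorem 1.1]{auroux},
for the stratification of $\bigoplus_i L_i$ by coordinate subspaces. It provides sections
$s_i$ of $L_i$ and an $\eta > 0$ with these properties. The $s_i$ are bounded in $C^2$, and
$\bar\partial s_i$ is $O(k^{-1/2})$ in $C^1$. At any point, the map $(\nabla s_i)_{i \in I}$,
where $I$ is the set of indices with $|s_i| \leq \eta$, has a right inverse of norm at most
$1/\eta$. The zero sets are then almost $J$-holomorphic, and meet transversally and positively
in double points. Let $D$ be their union, each connected component $C$ having the weight $a_i$
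of its section. For large $k$, both $C^2 = \int_C (k\o + \eta_i)$ and
$2\,\mathrm{genus}(C) - 2 = C^2 - c_1(M) \cdot C$ are positive. Set
\[
\lambda = -\frac{1}{2\pi}\sum_i a_i\, \mathrm{Im}\frac{\nabla s_i}{s_i}, \qquad
\psi = -\frac{1}{2\pi}\sum_i a_i \log|s_i|.
\]
Then $d\lambda = k\o$, and the periods over meridians are as stated. With
$d^c\psi = -d\psi \circ J$ and $\mu = \min_i |s_i|$, one has
$|\lambda - d^c\psi| = O(k^{-1/2}/\mu)$.

Suppose that $\mu \leq \eta$. The right inverse gives a vector of length at most $1/\eta$ along
which the smallest $|s_i|$ has derivative one, while the other sections with index in $I$ have
derivative zero. Hence there are constants $c,\eta' > 0$ such that $|d\psi| \geq c/\mu$
wherever $\mu \leq \eta'$. In that region $|\lambda - d^c\psi| = O(k^{-1/2})|d\psi|$, so $\psi$
has positive derivative along the Liouville vector field. Choose $R$ such that $\psi \geq R$
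implies $\mu \leq \eta'$. On $\{\psi \leq R\}$ all the $|s_i|$ are bounded below, so
$\lambda - d^c\psi$ is $O(k^{-1/2})$ in $C^1$. Linear interpolation is then a Liouville
homotopy from $\lambda$ to $d^c\psi$, and $dd^c\psi$ tames $J$. The Liouville vector field $Y$
of $d^c\psi$ satisfies $d\psi(Y) = dd^c\psi(Y,JY)$, so it is gradient-like. A small
perturbation which makes $\psi$ Morse yields a Weinstein structure.

Now fix $k$, and write $\o$ for $k\o$. To obtain a plumbing we make $\o$ standard near the
nodes. At a node, the two vanishing sections give coordinates $z \in \C^2$, whose complex
structure $J'$ is tamed by $\o$. Let $\nu = O(|z|)$ be a primitive of $\o_{\C^2} - \o$. Let
$\chi$ be a cutoff function with $|z||d\chi|$ small, equal to one near the node and supported
in a very small ball. Replace $\o$ by $\o + d(\chi\nu)$ and $\lambda$ by $\lambda + \chi\nu$.
The new form, and those on the segment joining it to the old one, tame $J'$ with uniform
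constants. By Moser's theorem, the symplectic manifold has not changed. Near the node,
$\lambda + d\psi \circ J'$ is bounded, while $|d\psi|$ is at least of order $1/|z|$. So $\psi$
still increases along the Liouville vector field if the ball is small enough. Since the
components of $D$ have positive square, we can choose forms $\kappa_i$ as required, and the
symplectic neighbourhood theorem provides a plumbing. \qed

\medskip
Next, we show that plumbings fill out everything except a skeleton.

\begin{lemma} \label{th:basin}
There is a primitive $\lambda'$ of $\o$ on $M \setminus D$, with $\lambda' - \lambda$ exact,
and a compact set $W' \subset M \setminus D$, with the following property. The Liouville flow
$\Lambda'$ of $\lambda'$ maps $W'$ into itself for negative times, and for every $s \geq 0$
the complement of $(\Lambda')^{-s}(W')$ in $M$ is a plumbing.
\end{lemma}

\proof Start with a plumbing $N$ of size $u < 1$. By \eqref{eq:weights}, the integral of
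$\o_i - a_i\kappa_i$ over $C_i$ is the sum of the weights $a_j$ of the other branches at its
nodes. Hence this form has a primitive $\beta_i$, away from the nodes, which equals
$(\rho_j - a_j)\alpha_j$ in the bidiscs. The forms
\[
\lambda' = (\rho_i - a_i)\alpha_i + \pi_i^*\beta_i
\]
fit together to a primitive of $\o$ on $N \setminus D$. The closed form $\lambda' - \lambda$
has zero periods on meridians, so its class comes from $H^1(D;\R)$. After adding to the
$\beta_i$ closed forms which vanish in the bidiscs, we may assume that it is exact. By
cutting off a primitive and shrinking $N$, we can then extend $\lambda'$ to $M \setminus D$.
Put $W' = M \setminus N$.

On $N \setminus D$ the flow $(\Lambda')^s$ commutes with the circle actions and multiplies each
$\rho_i - a_i$ by $e^s$. Enlarge $M \setminus D$ by allowing all the $\rho_i$ to take arbitrary
negative values. The formulae for $\o$ remain nondegenerate, because $\kappa_i \geq 0$, and the
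flow becomes complete. For $e^s = 1+c$, it maps $M \setminus D$ onto the set where all
$\rho_i > -ca_i$. Being equivariant, this map extends to a symplectic isomorphism from
$(M,(1+c)\o)$ to the symplectic cut at $\rho_i = -ca_i$. In the cut manifold, the complement of
$W'$ is a union of disc bundles with fibre areas $(u+c)a_i$ and the same curvatures $\kappa_i$
as before. Its preimage in $M$ is a plumbing of size $(u+c)/(1+c)$. \qed

\medskip
We can now prove Theorem \ref{th:one}. Let $W$ be a sublevel set of $\psi$, at a level above
$R$, whose interior contains $W'$. Let $V$ be the completion of $(W,\lambda)$, with Liouville
flow $\Lambda$. By Lemma \ref{th:divisor}, $M \setminus D$ is an open subset of $V$ which is
invariant under $\Lambda^{-s}$ for $s \geq 0$.

If $d(\phi,\id)$ is small, $\phi$ maps $W$ into $M \setminus D$, and we have a class
$a = [\phi^*\lambda - \lambda] \in H^1(W;\R)$. For a disc $B \subset M$ with boundary in $W$,
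\[
\textstyle\int_{\partial B} \lambda = \int_B \o - \sum_i a_i\,(B \cdot C_i).
\]
Both terms on the right are unchanged when $B$ is replaced by $\phi(B)$. So $a$ vanishes on
meridians, and is the restriction of a unique class in $H^1(M;\R)$. It tends to zero with
$d(\phi,\id)$, by the following argument of Sikorav \cite{sikorav}. Fix finitely many
Lagrangian tori in the interior of $W$ whose loops span $H_1(W;\R)$; there is one near each
embedded loop. For such a torus $T$, the image $\phi(T)$ lies in a small neighbourhood of the
zero section of $T^*T$. Its translate by the constant one-form in the class $-a|T$ is exact,
hence meets the zero section \cite{gromov}. Thus $a|T$ is small.

After composing $\phi$ with the time-one map of the symplectic vector field dual to a small
harmonic one-form, we may therefore assume that $a = 0$. It suffices to show that $\phi$ is
then Hamiltonian. Proposition \ref{th:weinstein} gives exact symplectic embeddings
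$\phi_t: W \to V$ running from $\phi$ to the inclusion. Choose $\sigma$ so large that
$\Lambda^{-\sigma}$ maps all their images into $M \setminus D$. For $0 \leq s \leq \sigma$,
\[
\Lambda^{-s} \circ \phi_t \circ (\Lambda')^s
\]
is an exact symplectic embedding of a neighbourhood of $(\Lambda')^{-\sigma}(W')$. It takes
values in $M \setminus D$ if $t = 0$, $s = \sigma$ or $t = 1$. These three sides of the
parameter square form an exact isotopy from $\phi$ to the inclusion, which extends to a
Hamiltonian isotopy of $M$. Hence $\phi$ is Hamiltonian isotopic to a map which is the identity
near $(\Lambda')^{-\sigma}(W')$. By Lemma \ref{th:basin} and Proposition \ref{th:plumbing}, that
map is Hamiltonian. This proves Theorem \ref{th:one}.

For Theorem \ref{th:two}, suppose that $\phi_n \in \Ham(M,\o)$ converge uniformly to
$\phi \in \Symp(M,\o)$. Then $d(\phi\phi_n^{-1},\id) \to 0$. By Theorem \ref{th:one}, $\phi$ is
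the endpoint of symplectic isotopies whose fluxes tend to zero. The differences of these fluxes
lie in the flux group, which is discrete by Ono's theorem \cite{ono}. So the fluxes are
eventually zero, and $\phi$ is Hamiltonian.

Finally, since $d$ is right-invariant, Theorem \ref{th:one} says that any two automorphisms at
distance less than $\epsilon$ have the same class in $\Gamma$. The class therefore extends
uniquely to a locally constant homomorphism on $\overline{\Symp}(M,\o)$. Its kernel is the
closure of $\Symp_0(M,\o)$, which is connected. This proves Corollary \ref{th:homeo}.

\end{document}
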